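\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\ep{{\varepsilon}}
\def\vf{{\varphi}}
\def\cT{{\mathcal T}}
\def\cS{{\mathcal S}}
\def\ov{\overline}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\begin{frontmatter}

\title{Nonlinear Fokker--Planck and McKean--Vlasov equations as hydrodynamic limits of nonreversible particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the nonlinear Fokker--Planck equation
$$u_t-\Delta\beta(u)+{\rm div}(D(x)b(u)u)=0,\qquad u(0)=\mu,\qquad x\in\R^d,\ d\ge1,$$
from $N$ Brownian particles whose diffusivity and drift depend on the neighbours within distance $N^{-1/d}$. At this range the number of neighbours is of order one. The dynamics is in general not reversible, and its invariant measures are unknown. We assume that the diffusivity is close to a constant in a Lipschitz norm, with a threshold depending only on $d$. We construct $\beta$ and $b$ and prove, for every initial probability measure $\mu$ and every $D\in L^\infty$, that the empirical density converges to $u$. The empirical law of the paths converges to the law of the corresponding McKean--Vlasov SDE. The main tool is a gradient estimate, uniform in the number of particles, which comes from their indistinguishability.
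\end{abstract}
\end{frontmatter}

\section{Introduction}\label{s1}

We study the microscopic origin of the nonlinear Fokker--Planck equation (NFPE)
\begin{equation}\label{e1.1}
u_t-\Delta\beta(u)+{\rm div}(Db(u)u)=0\ \mbox{ in }(0,T)\times\R^d,\qquad u(0)=\mu,
\end{equation}
where $\mu$ is a probability measure, and of the McKean--Vlasov equation
\begin{equation}\label{e1.2}
\begin{array}{l}
dX_t=D(X_t)b(u(t,X_t))dt+\left(\dfrac{2\beta(u(t,X_t))}{u(t,X_t)}\right)^{1/2}dW_t,\\[3mm]
{\rm Law}(X_t)=u(t,x)dx,\qquad {\rm Law}(X_0)=\mu.
\end{array}
\end{equation}
The particles $X=(X^1,\dots,X^N)$ solve
\begin{equation}\label{e1.3}
dX^i_t=D_\ep(X^i_t)B_i(X_t/\ep)dt+\sqrt{2A_i(X_t/\ep)}\,dW^i_t,\qquad\ep=N^{-1/d},
\end{equation}
with independent Brownian motions $W^i$ in $\R^d$.

Here $A$ and $B$ are {\it local functions}. A local function $G$ is a real function of a finite multiset of points of the open unit ball. To the particle $j$ of a configuration $x=(x_1,\dots,x_n)\in\R^{dn}$ it assigns the number
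$$G_j(x)=G(\{x_i-x_j;\ i\ne j,\ |x_i-x_j|<1\}).$$
Let $\|G\|$ be the least $\kappa$ such that, for every $n$, the $G_j$ are Lipschitz and
\begin{equation}\label{e1.4}
\max_j|G_j|\le\kappa,\quad\max_j\sum_i|\nabla_iG_j|\le\kappa,\quad\max_i\sum_j|\nabla_iG_j|\le\kappa\quad\mbox{a.e.}
\end{equation}
All local functions below have finite norm. Our hypotheses are the following.
\begin{itemize}
\item[(i)] {\it $\|A-1\|\le\delta_0$, where $\delta_0\in(0,\frac14]$ is a constant depending only on $d$.}
\item[(ii)] {\it $D:\R^d\to\R^d$ is bounded and Borel, $D_\ep\to D$ in $L^1_{\rm loc}$, and the $D_\ep$ are Lipschitz with $\sup_\ep(|D_\ep|_\infty+\ep|\nabla D_\ep|_\infty)<\infty$.}
\item[(iii)] $\|B\|<\infty$.
\end{itemize}
In (ii) one may take for $D_\ep$ the mollification of $D$ at scale $\ep$, or $D$ itself if it is Lipschitz.

The basic example is a kernel estimate of the density from the $k$ nearest neighbours. Let $r_l(j)\in[0,\infty]$ be the distance from $x_j$ to its $l$-th nearest neighbour, and let $V$ be Lipschitz with $V=0$ on $[1,\infty]$. Set
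\begin{equation}\label{e1.5}
A_j=a\Big(\frac1k\sum_{l=1}^kV(r_l(j))\Big),\qquad a(0)=1.
\end{equation}
If all distances are distinct, a point is among the $k$ nearest neighbours of at most $C(d)k$ others \cite{Stone}. Hence $\|A-1\|\le C(d)\,{\rm Lip}(a)\,{\rm Lip}(V)$ for every $k$.

V. Barbu and M. R\"ockner \cite{BR} solved \eqref{e1.1} with measures as initial data and obtained from it weak solutions to \eqref{e1.2}. (For uniqueness, see \cite{BR2}.) In McKean's picture \cite{McK}, equation \eqref{e1.2} describes one particle among many. As its coefficients depend on the density at a single point, the range $\ep$ of the interaction has to tend to zero. This limit has been studied mostly in the {\it moderate regime} $N\ep^d\to\infty$, starting with K. Oelschl\"ager \cite{Oel} and, for interaction in the diffusion coefficient, with B. Jourdain and S. M\'el\'eard \cite{JM}. See also \cite{FP,CHH,Wod}, and \cite{Full}, where the porous media equation is obtained in the full moderate regime. There each particle has a diverging number of neighbours, and the nonlinearity is identified by a law of large numbers.

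In the {\it hydrodynamic regime} $N\ep^d=1$ of \eqref{e1.3} the nonlinearity is instead determined by the long time behaviour of the microscopic dynamics. The entropy methods \cite{GPV,Var,Yau,KL} identify it from an explicitly known family of invariant measures. Such a family is also used in the results on tagged particles \cite{Rez,JLS} and in the homogenization approach of \cite{GGM}. Other methods use convexity \cite{Fritz} or an order preserved by the dynamics \cite{BGRS}. None of these structures is available for \eqref{e1.3}, however small $\delta_0$ is. The conservation of particles also excludes a spectral gap uniform in the volume, and the stationary states of nonreversible conservative systems are expected to have long range correlations \cite{GLMS}. The closest perturbative result known to us is that of J. Bricmont and A. Kupiainen \cite{BK}, who proved by renormalization that a finite amount of energy spreads diffusively in certain coupled map lattices.

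We prove here the hydrodynamic limit and propagation of chaos for \eqref{e1.3}, from arbitrary initial configurations. To our knowledge, this is the first derivation of a nonlinear diffusion equation for a full neighbourhood of finite range interactions, with no reversibility, monotonicity or information on invariant measures.

The new ingredient is Theorem \ref{t3.2}. In the Bakry--\'Emery computation \cite{BE} for a function $\Phi$ of the configuration, the interaction produces an error of order $\ep^{-1}$. By translation invariance it involves only the differences $\nabla_i\Phi-\nabla_j\Phi$ for neighbours $i,j$. If $\Phi$ is symmetric, these change sign when the two labels are exchanged, and we show that they are therefore controlled by the dissipation. This use of antisymmetry is analogous to the local exclusion estimate for fermions \cite{DL}. It is made quantitative by the log-Harnack inequality of \cite{RW,Wang}. We also use the comparison of successive scales from quantitative homogenization (see \cite{GGM}), the local compactness argument of \cite{GPV}, and the $L^p$-perturbation method of \cite{SV}.

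Section \ref{s2} contains the main results and Section \ref{s3} the gradient estimate. The functions $\beta$ and $b$ are constructed in Section \ref{s4}. Section \ref{s5} deals with the convergence to \eqref{e1.1}, and Section \ref{s6} with the convergence to \eqref{e1.2}.

\medskip\noindent{\bf Notation.} $\nabla_i$ and $\Delta_i$ act on the position of the $i$-th particle, and $\tau_{ij}$ exchanges the particles $i$ and $j$. We write $\la\nu,f\ra=\int f\,d\nu$ and $Q_T=(0,T)\times\R^d$, and $\|\cdot\|_{L^s}$ is the norm of $L^s(Q_T)$. We fix the weight
$$\omega(y)=\exp(-\sqrt{1+|y|^2}),\qquad y\in\R^d.$$
For $r\in(0,1]$ and a signed measure $m$, we set $\|m\|_r=\sum_K\omega_K|m(K)|$. Here $K$ runs over the half-open cubes of the grid $r{\mathbb Z}^d$, and $\omega_K$ is the value of $\omega$ at the centre of $K$. A number $\rho$ also denotes the measure $\rho\,dx$. We often use Schur's test: a nonnegative matrix with row and column sums at most $\kappa$ has $\ell^2$-operator norm at most $\kappa$. In Sections \ref{s3} and \ref{s4}, constants $C$ depend only on $d$.

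\section{The hydrodynamic limit for NFPE \eqref{e1.1}}\label{s2}

We need the dynamics for any $\ep\in(0,1]$ and any finite number $n$ of particles. Consider
\begin{equation}\label{e2.1}
dX^i_t=c_i(X_t)dt+\sqrt{2A_i(X_t/\ep)}\,dW^i_t,\qquad i=1,\dots,n,
\end{equation}
with $c$ bounded and Lipschitz. This system has a unique strong solution. We call it {\it driftless} if $c=0$. A configuration $y$ is identified with the measure $\nu=\ep^d\sum_i\delta_{y_i}$. For a local function $G$ and $\vf\in C^\infty_0(\R^d)$, we set
$$\nu_t=\ep^d\sum_i\delta_{X^i_t},\quad\nu^G_t=\ep^d\sum_iG_i(X_t/\ep)\delta_{X^i_t},\quad Z_s(\vf,G)=\int_0^s\la\nu^G_t,\vf\ra dt.$$

Our first result says that space-time averages of local functions depend on the initial configuration only through its density.

\begin{theorem}\label{t2.1}
Assume {\rm(i)}, with $\delta_0=\delta_0(d)$ sufficiently small. For each local function $G$ there is a function $\ov G:[0,\infty)\to\R$ with the following property. Let $\ep\to0$, and start the driftless system from deterministic configurations such that $\nu_0\to\rho\,dx$ vaguely and $\la\nu_0,\omega\ra\to\rho\int\omega\,dx$. Then
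\begin{equation}\label{e2.2}
\E\Big|Z_1(\vf,G)-\ov G(\rho)\int\vf\,dx\Big|\to0,\qquad\forall\vf\in C^\infty_0(\R^d).
\end{equation}
The map $G\mapsto\ov G$ is linear, $\ov1(\rho)=\rho$, and
\begin{gather}
|\ov G(\rho)|\le\|G\|\rho,\qquad|\ov G(\rho)-\ov G(\rho')|\le C(d)\|G\|\,|\rho-\rho'|,\label{e2.3}\\
\lim_{\rho\to0}\ov G(\rho)/\rho=G(\emptyset).\label{e2.4}
\end{gather}
\end{theorem}

The coefficients of \eqref{e1.1} are now defined by
\begin{equation}\label{e2.5}
\beta(\rho)=\ov A(\rho),\qquad b(\rho)\rho=\ov B(\rho).
\end{equation}
Quotients $\ov G(\rho)/\rho$ are extended to $\rho=0$ by \eqref{e2.4}. Thus $b$ is bounded and continuous, and $|\beta'-1|\le C(d)\delta_0$ a.e.

\begin{definition}\label{d2.2}
A nonnegative $u\in L^\infty(0,T;L^1(\R^d))$ is a {\it distributional solution} to \eqref{e1.1} if, for all $\psi\in C^\infty_0([0,T)\times\R^d)$,
$$\int_{Q_T}\big(u\psi_t+\beta(u)\Delta\psi+b(u)uD\cdot\nabla\psi\big)dt\,dx+\la\mu,\psi(0,\cdot)\ra=0.$$
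For a {\it weak solution} to \eqref{e1.2}, the identity ${\rm Law}(X_t)=u(t,x)dx$ is required for a.e. $t$.
\end{definition}

The main result of the paper is the following.

\begin{theorem}\label{t2.3}
Let $d\ge1$. Assume {\rm(i), (ii), (iii)}, with $\delta_0=\delta_0(d)$ sufficiently small, and define $\beta,b$ by \eqref{e2.5}. Let $T>0$ and let $\mu$ be any probability measure on $\R^d$. Then \eqref{e1.1} has a unique distributional solution $u$, and \eqref{e1.2} has a weak solution, unique in law, with marginal densities $u$. Denote its law by $\Pi$.

Let $X$ solve \eqref{e1.3}, with initial positions independent of the Brownian motions and such that $\frac1N\sum_i\delta_{X^i_0}\to\mu$ weakly in probability. Then
\begin{equation}\label{e2.6}
\Pi^N:=\frac1N\sum_{i=1}^N\delta_{X^i}\longrightarrow\Pi\quad\mbox{weakly on }C([0,T];\R^d),\mbox{ in probability.}
\end{equation}
If the initial positions are exchangeable, the law of $(X^1,\dots,X^m)$ converges to $\Pi^{\otimes m}$ for every $m$.
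\end{theorem}

No entropy bound or local equilibrium is assumed at time zero. For instance, all particles may start at the same point.

\begin{remark}\label{r2.4}
The limit is in general nonlinear. In example \eqref{e1.5}, a cube of diameter $r$ contains at most $k$ particles with $r_k(j)>r$. By \eqref{e2.2}, this gives $|\beta(\rho)-a(V(0))\rho|\le Cr\rho+Ckr^{-d}$. Hence $\beta(\rho)/\rho\to a(V(0))$ as $\rho\to\infty$, whereas $\beta(\rho)/\rho\to1$ as $\rho\to0$.

The dynamics is in general not reversible, even without drift. A reversible density $m$ satisfies $\nabla_j(A_jm)=0$ for all $j$, which forces $\nabla_i\nabla_j\log(A_i/A_j)=0$. Let $d\ge2$ and $k=1$, and let $a\circ V$ be smooth and not constant. This identity then fails where $x_i$ is the nearest neighbour of $x_j$, $(a\circ V)'(|x_i-x_j|)\ne0$, and a third particle is nearest to $x_i$.
\end{remark}

\begin{remark}\label{r2.5}
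Theorem \ref{t2.3} is perturbative in $A$, though not in $B$, $D$, $T$ or $\mu$. It does not cover degenerate $\beta$. Nor does it cover kernel sums over all neighbours, which in general violate \eqref{e1.4}. Some restriction on $A$ is to be expected, since phase separation is predicted when the mobility decreases strongly with the density \cite{TC}.
\end{remark}

\section{Regularizing effect of the exchange of particles}\label{s3}

In this section $n$ is fixed. We use only the following properties of the families $(A_j)$ and $(G_j)$: they satisfy the bounds \eqref{e1.4}, they are equivariant under permutations, they are invariant under a common translation of all particles, and $\nabla_iA_j=\nabla_iG_j=0$ for $|x_i-x_j|>2$. These properties are preserved by convolution in $\R^{dn}$ with a radial mollifier of small support.

\begin{lemma}\label{l3.1}
Assume {\rm(i)}. Let the drift $c:\R^{dn}\to\R^{dn}$ in \eqref{e2.1} commute with permutations and have Lipschitz constant at most $\ep^{-2}$. For each $R>0$ there is $C_R$, depending only on $R$ and $d$, with the following property. If $|y_i-y_j|\le R\ep$ and $U:\R^{dn}\to\R^m$ is Borel with $U\circ\tau_{ij}=-U$, then
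\begin{equation}\label{e3.1}
|z|^2\le C_R\,\E_y|U(X_{\ep^2})-z|^2,\qquad\forall z\in\R^m.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} By diffusive scaling we may take $\ep=1$, and it suffices to treat $m=1$. We use Theorem 1.1(1) of \cite{Wang}. If the coefficients of $dX=c(X)dt+\sigma(X)dW$ satisfy $\sigma^*\sigma\ge I$ and
$$\|\sigma(x)-\sigma(y)\|^2_{HS}+2(c(x)-c(y))\cdot(x-y)\le K|x-y|^2,$$
then, in any dimension and for every bounded Borel $f\ge1$,
$$\E_x\log f(X_1)\le\log\E_yf(X_1)+\frac{K|x-y|^2}{2(1-e^{-K})}.$$
By \eqref{e1.4} and Schur's test, this applies to \eqref{e2.1} with $K=K(d)$.

Let $x=\tau_{ij}y$ and $\pi=\PP_y(U(X_1)\le0)$. By equivariance,
$$\PP_x(U(X_1)\le0)=\PP_y(U(X_1)\ge0)\ge1-\pi.$$
The choice $f=1+M{\bf1}_{\{U\le0\}}$ gives
$$(1-\pi)\log(1+M)\le\log(1+M\pi)+CR^2.$$
Fix $M\ge2$ with $\frac12\log(1+M)>\log2+CR^2$. Then $\pi\ge1/M$. The same holds for $-U$. So $|U(X_1)-z|\ge|z|$ with probability at least $1/M$, and \eqref{e3.1} follows.\hfill$\Box$

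\medskip
For $s\in[0,2]$, we define by means of the driftless system
$$F_s(y)=F_s(\nu;\vf,G)=\E_yZ_s(\vf,G),\qquad\Lambda=\|G\|\sup_{\R^d}\frac{|\vf|+|\nabla\vf|}\omega.$$

\begin{theorem}\label{t3.2}
Assume {\rm(i)}, with $\delta_0=\delta_0(d)$ sufficiently small. Then $F_s$ is locally Lipschitz and, for all $n$, $\ep\in(0,1]$ and $s\in[0,2]$,
\begin{equation}\label{e3.2}
\sum_i\frac{|\nabla_iF_s(y)|^2}{\omega(y_i)}\le C\Lambda^2\ep^d\la\nu,\omega\ra\quad\mbox{a.e.}
\end{equation}
Along every $C^1$-curve $\theta\mapsto y(\theta)$ we have, for a.e. $\theta$,
\begin{equation}\label{e3.3}
\Big|\frac d{d\theta}F_s(y)\Big|\le C\Lambda\la\nu,\omega\ra^{1/2}\Big(\ep^d\sum_i\omega(y_i)|\dot y_i|^2\Big)^{1/2}.
\end{equation}
If $X$ solves \eqref{e2.1} with $X_0=y$ and $\max_i|c_i|\le\kappa\le1$, then
\begin{equation}\label{e3.4}
\E|Z_s(\vf,G)-F_s(y)|\le C\Lambda\big(\kappa\la\nu,\omega\ra+(\ep^d\la\nu,\omega\ra)^{1/2}\big).
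\end{equation}
\end{theorem}

\noindent{\bf Proof.} We may assume that $\|G\|=1$. Under the mollification described above, the solutions to \eqref{e2.1} converge in $L^2$, uniformly with respect to the initial point. So we may also assume that $A_j$ and $G_j$, and hence $F_s$, are smooth with bounded derivatives. In this proof $A_j,G_j$ stand for $A_j(y/\ep),G_j(y/\ep)$. Since $|\nabla\omega|+|\Delta\omega|\le C\omega$, It\^o's formula gives, for $\kappa\le1$,
\begin{equation}\label{e3.5}
\E_y\,\omega(X^i_t)\le C\omega(y_i),\qquad t\le2.
\end{equation}

\noindent{\bf Step 1. The equation for the gradient.} Let $L=\sum_jA_j\Delta_j$. Set $\Phi(t,y)=\ep^{-d}F_{s-t}(y)$ for $t\le s$, and $\Phi=0$ for $t>s$. Then $\Phi$ is symmetric in $y$, and $(\partial_t+L)\Phi=-\sum_j\vf(y_j)G_j$ for $t<s$. We put
\begin{gather*}
\lambda_i=\omega(y_i)^{-1/2},\qquad Y_i=\lambda_i\nabla_i\Phi,\qquad H_i^2=\sum_k|\nabla_kY_i|^2,\\
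f_i=\lambda_i(|\vf|+|\nabla\vf|)(y_i),\qquad w_{ij}=\ep\,(\delta_0^{-1}|\nabla_iA_j|+|\nabla_iG_j|).
\end{gather*}
The row and column sums of $(w_{ij})$ are at most $2$, and $w_{ij}=0$ for $|y_i-y_j|>2\ep$. Differentiating the equation for $\Phi$, we get
\begin{equation}\label{e3.6}
(\partial_t+L)Y_i=-\sum_j\Gamma_{ij}+R_i,
\end{equation}
where
\begin{align*}
\Gamma_{ij}&=\lambda_j\big(\Delta_j\Phi\,\nabla_iA_j+\vf(y_j)\nabla_iG_j\big),\\
R_i&=\sum_j\Big(1-\frac{\lambda_i}{\lambda_j}\Big)\Gamma_{ij}-\lambda_iG_i\nabla\vf(y_i)+A_i\big(\Delta_i\lambda_i\,\nabla_i\Phi+2\nabla_i^2\Phi\,\nabla_i\lambda_i\big).
\end{align*}
The first two derivatives of $\lambda_i$ are bounded by $C\lambda_i$. Hence $\lambda_i|\nabla^2_i\Phi|\le H_i+C|Y_i|$, and $|1-\lambda_i/\lambda_j|\le C\ep$ whenever $w_{ij}\ne0$. Together with Schur's test, this yields
\begin{equation}\label{e3.7}
\begin{array}{c}
|\Gamma_{ij}|\le C\ep^{-1}w_{ij}(\delta_0H_j+|Y_j|+f_j),\\[2mm]
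\sum_i|R_i|^2\le C\sum_i(H_i^2+|Y_i|^2+f_i^2).
\end{array}
\end{equation}
By translation invariance, $\sum_i\Gamma_{ij}=0$ for every $j$. Therefore,
\begin{equation}\label{e3.8}
\sum_{i,j}Y_i\cdot\Gamma_{ij}=\sum_{i,j}(Y_i-Y_j)\cdot\Gamma_{ij}.
\end{equation}

\noindent{\bf Step 2. The energy inequality.} We evaluate all functions at $(t,X_t)$, where $X$ is the driftless process started at $y$. For $t\le s$, let
\begin{gather*}
{\sf e}(t)=\E\sum_i|Y_i|^2,\qquad{\sf h}(t)=\E\sum_iH_i^2,\qquad{\sf f}(t)=\E\sum_if_i^2,\\
{\sf m}(t)=\ep^{-2}\,\E\sum_{i,j}w_{ij}|Y_i-Y_j|^2,
\end{gather*}
and let all four be zero for $t>s$. They are finite, since $X_t$ has Gaussian tails. By It\^o's formula, \eqref{e3.6} and \eqref{e3.8},
$${\sf e}'=2\,\E\Big(\sum_{i,k}A_k|\nabla_kY_i|^2+\sum_iY_i\cdot R_i-\sum_{i,j}(Y_i-Y_j)\cdot\Gamma_{ij}\Big).$$
We have $2A_k\ge\frac32$ and ${\sf e}(s)=0$. So \eqref{e3.7} and the Cauchy--Schwarz inequality give
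\begin{equation}\label{e3.9}
{\sf e}(t)+\int_t^s{\sf h}\le C\int_t^s({\sf e}+{\sf f})+C\Big(\int_t^s(\delta_0^2{\sf h}+{\sf e}+{\sf f})\Big)^{1/2}\Big(\int_t^s{\sf m}\Big)^{1/2}.
\end{equation}

\noindent{\bf Step 3. The exchange of labels.} Since $\Phi$ is symmetric, the function $U=(Y_i-Y_j)(t+\ep^2,\cdot)$ satisfies $U\circ\tau_{ij}=-U$. On the event $w_{ij}(X_t)\ne0$ we apply Lemma \ref{l3.1}, conditionally on $X_t$, with $R=2$ and $z=(Y_i-Y_j)(t,X_t)$. We multiply by $w_{ij}(X_t)$ and sum over $i,j$. This gives
$${\sf m}(t)\le C\ep^{-2}\,\E\sum_i|Y_i(t+\ep^2,X_{t+\ep^2})-Y_i(t,X_t)|^2.$$
The martingale parts of these increments contribute at most $C\int_t^{t+\ep^2}{\sf h}$ to the expectation. By \eqref{e3.6}, \eqref{e3.7} and Schur's test, the drift parts contribute at most $C\ep^2\int_t^{t+\ep^2}\ep^{-2}({\sf h}+{\sf e}+{\sf f})$. Integrating in time, we obtain
\begin{equation}\label{e3.10}
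\int_t^s{\sf m}\le C\int_t^s({\sf h}+{\sf e}+{\sf f}).
\end{equation}

\noindent{\bf Step 4. Conclusion.} By \eqref{e3.9}, \eqref{e3.10} and Young's inequality,
$${\sf e}(t)+\int_t^s{\sf h}\le\Big(\frac12+C\delta_0\Big)\int_t^s{\sf h}+C\int_t^s({\sf e}+{\sf f}),$$
with $C$ independent of $\delta_0\le\frac14$. Choose $\delta_0$ so that $C\delta_0\le\frac12$. Gronwall's lemma and \eqref{e3.5} then yield
$${\sf e}(0)\le C\int_0^s{\sf f}\le C\Lambda^2\sum_i\omega(y_i).$$
This is \eqref{e3.2}, and \eqref{e3.3} follows by the Cauchy--Schwarz inequality.

For the process with drift, It\^o's formula reads
$$Z_s(\vf,G)-F_s(y)=\int_0^s\sum_i\nabla_iF_{s-t}(X_t)\cdot\big(c_i\,dt+\sqrt{2A_i}\,dW^i_t\big).$$
By \eqref{e3.2}, we have $\sum_i|\nabla_iF_{s-t}|\le C\Lambda\la\nu_t,\omega\ra$ and $\sum_i|\nabla_iF_{s-t}|^2\le C\Lambda^2\ep^d\la\nu_t,\omega\ra$. So \eqref{e3.4} follows from \eqref{e3.5}.\hfill$\Box$

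\section{Proof of Theorem \ref{t2.1}}\label{s4}

We first show that $F_s$ is continuous for weak convergence of configurations, uniformly in $\ep$. We then compare an arbitrary configuration with a Poisson one. The Poisson law is in general not invariant, and it serves only as a reference initial condition.

\begin{lemma}\label{l4.1}
Let $\nu,\nu'$ be finite configurations, not necessarily with the same number of particles. If $\nu'\le\nu$, then
\begin{equation}\label{e4.1}
|F_s(\nu)-F_s(\nu')|\le C\Lambda\la\nu,\omega\ra^{1/2}\la\nu-\nu',\omega\ra^{1/2}.
\end{equation}
In general, for every $r\in(0,1]$,
\begin{equation}\label{e4.2}
|F_s(\nu)-F_s(\nu')|\le C\Lambda\big(r\la\nu+\nu',\omega\ra+r^{-1}\|\nu-\nu'\|_r\big).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $\nu'\le\nu$. Move each particle of $\nu-\nu'$ radially outwards with unit speed, in any direction if it is at the origin. After a distance $\theta$, its weight $\omega$ has been multiplied by at most $e^{1-\theta}$. So the integral of \eqref{e3.3} over $\theta\in(0,\infty)$ is bounded by the right hand side of \eqref{e4.1}.

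As $\theta\to\infty$, the value of $F_s$ tends to $F_s(\nu')$. Indeed, with probability tending to one, the displaced particles stay away from ${\rm supp}\,\vf$ and at distance greater than $\ep$ from the others up to time $s$. On this event, by locality and pathwise uniqueness, the others move as in the system started from $\nu'$. This proves \eqref{e4.1}.

In the general case, delete particles from $\nu$ and $\nu'$ until both have mass $\min(\nu(K),\nu'(K))$ in each cube $K$ of side $r$. By \eqref{e4.1}, this changes the two values of $F_s$ by at most $C\Lambda\la\nu+\nu',\omega\ra^{1/2}\|\nu-\nu'\|_r^{1/2}$. The remaining configurations are joined by straight segments inside the cubes. By \eqref{e3.3}, their values differ by at most $C\Lambda r\la\nu,\omega\ra$. Young's inequality now gives \eqref{e4.2}.\hfill$\Box$

\medskip
By \eqref{e4.1}, $F_s$ extends to infinite configurations with $\la\nu,\omega\ra<\infty$, as the limit along any increasing exhaustion by finite ones. The limit does not depend on the exhaustion. Lemma \ref{l4.1} remains valid. By \eqref{e3.5}, we also have $|F_s(\nu)|\le C\|G\|\,|\vf/\omega|_\infty\la\nu,\omega\ra$.

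Let $\rho>0$. Let $\zeta$ be the configuration whose points form a Poisson process of intensity
$$M=\rho\,\ep^{-d},$$
so that $\E\zeta=\rho\,dx$. Let $\zeta^R$ be its restriction to $\{|y|\le R\}$. The map $\vf\mapsto\E F_s(\zeta;\vf,G)$ is a translation invariant Radon measure, hence a multiple of the Lebesgue measure. After the change of variables $(t,y)\to(t/\ep^2,y/\ep)$, neither the dynamics nor the initial law depends on $\ep$. So there is a function $S=S_{G,\rho}$ on $[0,\infty)$ such that
\begin{equation}\label{e4.3}
\E F_s(\zeta;\vf,G)=\ep^2S(s\ep^{-2})\int\vf\,dx,\qquad\ep\le1,\ s\le2.
\end{equation}
By It\^o's formula, $F_s(\nu;\vf,1)=s\la\nu,\vf\ra+\int_0^sF_t(\nu;\Delta\vf,A)dt$. Since $\int\Delta\vf\,dx=0$, it follows that
\begin{equation}\label{e4.4}
S_{1,\rho}(t)=\rho t,\qquad\mbox{and hence}\qquad|S_{G,\rho}(t)|\le\|G\|\rho t.
\end{equation}

For a cube $K$ of side $r$, the variance of $\zeta(K)$ is $\rho^2r^d/M$. Also $\sum_K\omega_K\le Cr^{-d}$, so
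\begin{equation}\label{e4.5}
\E\|\zeta-\rho\|_r\le C\rho\,r^{-d/2}M^{-1/2}.
\end{equation}
We take $\nu'=\zeta$ in \eqref{e4.2}, average, and use $\la\nu,\omega\ra\le C(\rho+\|\nu-\rho\|_r)$. For every configuration $\nu$ this gives
\begin{multline}\label{e4.6}
\Big|F_s(\nu)-\ep^2S(s\ep^{-2})\int\vf\,dx\Big|\\
\le C\Lambda\big(r\rho+r^{-1}\|\nu-\rho\|_r+\rho\,r^{-1-d/2}M^{-1/2}\big).
\end{multline}

\begin{lemma}\label{l4.2}
The limit $\ov G(\rho)=\lim_{t\to\infty}S_{G,\rho}(t)/t$ exists. With $\gamma=\frac1{(d+4)(d+11)}$,
\begin{equation}\label{e4.7}
|\ep^2S(\ep^{-2})-\ov G(\rho)|\le C\|G\|\rho M^{-\gamma},\qquad\ep\le1.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $M\ge1$ and $\gamma_0=\frac1{d+4}$. Taking $\nu=\zeta$ and $r=M^{-\gamma_0}$ in \eqref{e4.6}, we get by \eqref{e4.5}
\begin{equation}\label{e4.8}
\E|F_1(\zeta)-\E F_1(\zeta)|\le C\Lambda\rho M^{-\gamma_0}.
\end{equation}

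Start the driftless system from $\zeta^R$, and call $\zeta^R_1$ its configuration at time $1$. We show that $\zeta^R_1$ is still close to $\rho\,dx$. Let $\psi\in C^\infty_0$ be supported in $\{|y|\le2\sqrt d\}$. By It\^o's formula, $\la\zeta^R_1,\psi\ra$ is the sum of $\la\zeta^R,\psi\ra$, of $Z_1(\Delta\psi,A)$ and of a stochastic integral. The first and the third term have standard deviation at most $C\|\psi\|_{C^1}\rho M^{-1/2}$. To the second we apply \eqref{e3.4} and \eqref{e4.8}, noting that $\E F_1(\zeta;\Delta\psi,A)=0$ by \eqref{e4.3}. We obtain
\begin{equation}\label{e4.9}
\limsup_{R\to\infty}\E|\la\zeta^R_1-\rho,\psi\ra|\le C\|\psi\|_{C^3}\,\rho M^{-\gamma_0}.
\end{equation}
The argument works for any exhaustion of $\R^d$ by balls. So, by translation invariance, \eqref{e4.9} holds for all translates of $\psi$.

For a cube $K$ of side $r$, choose smooth functions $\psi^-\le{\bf1}_K\le\psi^+$ with a transition layer of width of order $r^3$. Then $\int(\psi^+-\psi^-)dx\le Cr^{d+2}$ and $\|\psi^\pm\|_{C^3}\le Cr^{-9}$. By the translates of \eqref{e3.5}, $\E\zeta^R_1(K)\le C\rho$ uniformly in $K$ and $R$. So we may sum over $K$ by dominated convergence, and we find
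\begin{equation}\label{e4.10}
\limsup_{R\to\infty}\E\|\zeta^R_1-\rho\|_r\le C\rho\,(r^2+r^{-d-9}M^{-\gamma_0}).
\end{equation}

Fix $\vf$ with $\int\vf\,dx=1$. For $s\le1$, the Markov property gives
$$\E F_{1+s}(\zeta^R)-\E F_1(\zeta^R)=\E F_s(\zeta^R_1).$$
We estimate the right hand side by \eqref{e4.6} and \eqref{e4.10} with $r=M^{-\gamma}$, and let $R\to\infty$. With $t=\ep^{-2}$ and $t'=st$, the result is
\begin{equation}\label{e4.11}
|S(t+t')-S(t)-S(t')|\le C\|G\|\rho t\,(\rho t^{d/2})^{-\gamma},\qquad t\ge1,\ t'\le t.
\end{equation}
For $M<1$, this inequality is immediate from \eqref{e4.4}.

By \eqref{e4.11} with $t'=t$, the limit $S^*(t)=\lim_k2^{-k}S(2^kt)$ exists for every $t>0$, and
$$|S^*(t)-S(t)|\le C\|G\|\rho t\,(\rho t^{d/2})^{-\gamma},\qquad t\ge1.$$
Again by \eqref{e4.11}, $S^*$ is additive, and by \eqref{e4.4} it is locally bounded. So $S^*$ is linear, and the lemma follows.\hfill$\Box$

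\medskip\noindent{\bf Proof of Theorem \ref{t2.1} (continued).} We set $\ov G(0)=0$. Combining \eqref{e3.4}, \eqref{e4.6} and \eqref{e4.7}, we get the following estimate. If \eqref{e2.1} starts from any finite configuration $\nu$ and $\max_i|c_i|\le\kappa\le1$, then, for all $\rho\ge0$ and $r\in(0,1]$,
\begin{multline}\label{e4.12}
\E\Big|Z_1(\vf,G)-\ov G(\rho)\int\vf\,dx\Big|\le C\Lambda\Big(r\rho+r^{-1}\|\nu-\rho\|_r\\
+r^{-1-d/2}(\kappa+\ep^{d\gamma})(1+\rho+\la\nu,\omega\ra)\Big).
\end{multline}
Under the assumptions of the theorem, $\|\nu_0-\rho\|_r\to0$ for each $r$. So \eqref{e2.2} follows by letting $\ep\to0$ and then $r\to0$. Linearity is clear, and \eqref{e4.4} gives $\ov1(\rho)=\rho$ and the first bound in \eqref{e2.3}.

For the second bound, we realize all the Poisson configurations as images of the one with $\rho=1$ under $y\mapsto\rho^{-1/d}y$. As $\rho$ varies, the points move with velocities $\dot y_i=-y_i/(d\rho)$. Keep only the points which lie in $\{|y|\le R\}$ for $\rho=1$. By \eqref{e3.3},
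$$\E\Big|\frac d{d\rho}F_1\Big|\le C\Lambda\rho^{-1}(\E\la\zeta,\omega\ra)^{1/2}(\E\la\zeta,|y|^2\omega\ra)^{1/2}\le C\Lambda.$$
We integrate in $\rho$, and let $R\to\infty$ and then $\ep\to0$. This proves \eqref{e2.3}.

In \eqref{e2.4} we may assume that $G(\emptyset)=0$ and $\|G\|\le1$. Fix $M$ and let $\ep\to0$, so that $\rho=M\ep^d\to0$. By \eqref{e4.7} and \eqref{e4.1}, for a fixed $\vf$ with integral one,
$$|\ov G(\rho)|\le|\E F_1(\zeta^R)|+C\rho M^{-\gamma}+C\rho\Big(\int_{|y|>R}\omega\,dy\Big)^{1/2}.$$
The first coordinate of $X^i-X^j$ is a martingale whose quadratic variation grows at a rate between $3$ and $5$. By the occupation and Tanaka formulas, its expected time in $[-\ep,\ep]$ before time $1$ is at most $C\ep$. Isolated particles do not contribute to $Z_1$, and the law of the points of $\zeta^R$ does not depend on $\ep$. Hence $\E F_1(\zeta^R)=O(\ep^{d+1})=o(\rho)$. Letting $R\to\infty$ and $M\to\infty$ afterwards, we obtain \eqref{e2.4}.\hfill$\Box$

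\section{Convergence to \eqref{e1.1} with a measure as initial datum}\label{s5}

From now on we are in the setting of Theorem \ref{t2.3}, so that $\nu_t=\frac1N\sum_i\delta_{X^i_t}$. Constants may depend on $T$ and on the data, but not on $N$. Since the coefficients of \eqref{e1.3} are bounded, the measures $\E\nu_t$ are tight, uniformly in $N$ and $t\le T$.

Set $p=1+\frac1{2d}$ and $q=1+\frac1d$, and let
$$\cT g(t)=\int_0^t\Delta e^{(t-\tau)\Delta}g(\tau)d\tau,\qquad\cS k(t)=\int_0^t{\rm div}\,e^{(t-\tau)\Delta}k(\tau)d\tau.$$
Let $s\in\{p,q\}$. For every probability measure $m$ we have $\|e^{t\Delta}m\|_{L^s}\le C$, because $s<1+\frac2d$. By maximal $L^s$-regularity for $\partial_t-\Delta+\lambda$ (see \cite{Kry}, Chapter 4), $\cT$ is bounded for the norm $\|e^{-\lambda t}\cdot\|_{L^s}$ by a constant $c_*(d)$, independent of $\lambda\ge0$ and $T$. By Young's inequality, $\cS$ is bounded for this norm by $C\lambda^{-1/2}$. Put $\delta_*=1/(4c_*)$. Taking $\lambda$ large, we obtain the following lemma.

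\begin{lemma}\label{l5.1}
Let $w,f\in L^s(Q_T)$ and $w=f+\cT g-\cS k$, where $|g|\le\delta_*|w|$ and $|k|\le C_0|w|$. Then $\|w\|_{L^s}\le C(d,C_0,T)\|f\|_{L^s}$.
\end{lemma}

We extend $\beta$ and $\ov B$ to $\R$ as odd functions. We decrease $\delta_0$ so that $\delta_0\le\delta_*$ and $|\beta'-1|\le\delta_*$. By the contraction principle in the same norms, there is a unique $u\in L^p(Q_T)\cap L^q(Q_T)$ with
\begin{equation}\label{e5.1}
u=e^{t\Delta}\mu+\cT(\beta(u)-u)-\cS(D\ov B(u)).
\end{equation}

Fix an even $\vf\in C^\infty_0$, supported in the unit ball, with $\vf\ge0$ and $\int\vf\,dx=1$. Let $\vf_h=h^{-d}\vf(\cdot/h)$.

Every distributional solution $\tilde u$ to \eqref{e1.1} equals $u$. Indeed, $\vf_h*\tilde u$ is bounded and integrable, and by Duhamel's formula
$$\vf_h*\tilde u=e^{t\Delta}(\vf_h*\mu)+\cT(\vf_h*(\beta(\tilde u)-\tilde u))-\cS(\vf_h*(D\ov B(\tilde u))).$$
Since $\tilde u\ge0$, Lemma \ref{l5.1} bounds $\vf_h*\tilde u$ in $L^p\cap L^q$ uniformly in $h$. Letting $h\to0$, we see that $\tilde u$ solves \eqref{e5.1}.

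For the particles, let $h=\ell\ep$ with $\ell\in{\mathbb N}$. Let $Jf(t)=h^{-2}\int_{(t-h^2)^+}^tf(\tau)d\tau$. This operator is a contraction on $L^s(Q_T)$ and commutes with $\cT$ and $\cS$. For a curve of measures $m_t$, we write
$$[m]=J(\vf_h*m),\qquad u_N=[\nu].$$

\begin{lemma}\label{l5.2}
We have
\begin{equation}\label{e5.2}
u_N=Je^{t\Delta}(\vf_h*\nu_0)+\cT[\nu^{A-1}]-\cS[D_\ep\nu^B]+\xi_N,
\end{equation}
where $\E\|\xi_N\|^s_{L^s}\le C\ell^{-d(s-1)}$ for $s\in\{p,q\}$. Moreover, for every Borel $f$,
\begin{equation}\label{e5.3}
\E\|u_N\|^q_{L^q}\le C,\qquad\E\int_0^T\la\nu_t,|f(t,\cdot)|\ra dt\le C\|f\|_{L^{d+1}}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $v^i(t,x)=\vf_h(x-X^i_t)$. It\^o's formula for $\tau\mapsto(e^{(t-\tau)\Delta}\vf_h)(x-X^i_\tau)$ gives
\begin{equation}\label{e5.4}
v^i=e^{t\Delta}v^i(0)+\cT((A_i-1)v^i)-\cS(D_\ep(X^i)B_iv^i)+I^i,
\end{equation}
where $I^i(t,x)$ is a stochastic integral with respect to $W^i$. All the other terms have $L^s$-norm at most $C|\vf_h|_{L^s(\R^d)}$. Hence $\|I^i\|^s_{L^s}\le Ch^{-d(s-1)}$.

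For fixed $(t,x)$, the $I^i(t,x)$ are terminal values of orthogonal continuous martingales. Since $1<s\le2$, the Burkholder--Davis--Gundy and Doob inequalities give
$$\E\Big|\sum_iI^i\Big|^s\le C\,\E\Big(\sum_i\la I^i\ra\Big)^{s/2}\le C\sum_i\E\la I^i\ra^{s/2}\le C\sum_i\E|I^i|^s.$$
Thus $\xi_N=\frac1N\sum_iJI^i$ satisfies $\E\|\xi_N\|^s_{L^s}\le C(Nh^d)^{1-s}=C\ell^{-d(s-1)}$, and \eqref{e5.2} holds.

The first bound in \eqref{e5.3} follows from \eqref{e5.2} and Lemma \ref{l5.1}. Identity \eqref{e5.4} is valid for all $h>0$. Taking expectations in it and using Lemma \ref{l5.1}, we get $\|\E v^i\|_{L^q}\le C$ uniformly in $h$. This gives the second bound.\hfill$\Box$

\begin{theorem}\label{t5.3}
The function $u$ is the distributional solution to \eqref{e1.1}. Each subsequence of $\{N\}$ has a further subsequence along which, for suitable $\ell=\ell_N\to\infty$,
\begin{equation}\label{e5.5}
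h\to0,\qquad C_{2\ell^2}\,\ep^2\to0,
\end{equation}
with $C_R$ as in Lemma {\rm\ref{l3.1}}, and
\begin{equation}\label{e5.6}
\E\big\|[\chi\nu^G]-\chi\ov G(u)\big\|_{L^1}\to0
\end{equation}
for every local function $G$ and every bounded Borel function $\chi$ on $Q_T$.
\end{theorem}

\noindent{\bf Proof. Step 1. The density is locally constant.} Let ${\bf t}$ be uniform on $[0,T]$ and let ${\bf x}$ be standard Gaussian in $\R^d$, independent of each other and of the particles. Consider the point process
$$\eta^N=\sum_i\delta_{(X^i_{\bf t}-{\bf x})/\ep}.$$
As $N\ep^d=1$, its intensity measure is bounded by the Lebesgue measure. A translation by $z$ changes its law by at most $C\ep|z|$ in total variation. So, along a subsequence, $\eta^N$ converges in law, for the vague topology, to a stationary point process $\eta$ of finite intensity. By the mean ergodic theorem, there is a random variable $\rho$ such that $\ell^{-d}\eta(\ell K)\to\rho|K|$ in $L^1$ as $\ell\to\infty$, for every cube $K$.

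Let $\hat\nu=\ell^{-d}\sum_i\delta_{(X^i_{\bf t}-{\bf x})/h}$ and $\hat\rho=\hat\nu([0,1)^d)$. Then $\hat\nu(K)-\hat\rho|K|\to0$ in probability, if first $N\to\infty$ and then $\ell\to\infty$. The bound $\E\hat\nu\le dx$ controls the distant cubes, so the same is true of $\|\hat\nu-\hat\rho\|_r$ for each $r$. By a diagonal argument, we find $\ell_N\to\infty$, growing so slowly that \eqref{e5.5} holds and
\begin{equation}\label{e5.7}
\|\hat\nu-\hat\rho\|_{1/m}\to0\ \mbox{ in probability},\qquad\forall m\in{\mathbb N}.
\end{equation}

\noindent{\bf Step 2. Replacement of local functions.} Condition on $({\bf t},{\bf x})$ and on the past up to time ${\bf t}$. The processes $\tau\mapsto(X^i_{{\bf t}+h^2\tau}-{\bf x})/h$ solve \eqref{e2.1} with $1/\ell$ in place of $\ep$, with initial configuration $\hat\nu$, and with drift bounded by $Ch$. For them, $Z_1(\vf,G)=[\nu^G]({\bf t}+h^2,{\bf x})$.

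We apply \eqref{e4.12} with $\rho=\hat\rho$ and $r=1/m$, to $G$ and to the constant $1$. The expectations of $\hat\rho$ and $\la\hat\nu,\omega\ra$ are bounded. So, by \eqref{e5.7}, letting $N\to\infty$ and then $m\to\infty$, we get
$$[\nu^G]({\bf t}+h^2,{\bf x})-\ov G(\hat\rho)\to0,\qquad u_N({\bf t}+h^2,{\bf x})-\hat\rho\to0$$
in probability. Since $\ov G$ is Lipschitz, $[\nu^G]-\ov G(u_N)\to0$ locally in measure with respect to $\PP\otimes dt\otimes dx$. This difference is bounded by $Cu_N$. By \eqref{e5.3} and tightness it tends to zero in $L^1$, and by interpolation also in $L^p$:
\begin{equation}\label{e5.8}
\E\big\|[\nu^G]-\ov G(u_N)\big\|^s_{L^s}\to0,\qquad s\in\{1,p\}.
\end{equation}

Next, let $\chi_N$ be uniformly bounded Borel functions with $\chi_N\to\chi$ in $L^1_{\rm loc}$. Then
\begin{equation}\label{e5.9}
\E\big\|[\chi_N\nu^G]-\chi[\nu^G]\big\|^s_{L^s}\to0,\qquad s\in\{1,p\}.
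\end{equation}
For $s=1$, this is clear if $\chi_N=\chi=\tilde\chi$ is continuous with compact support. Replacing $\chi_N$ and $\chi$ by such a $\tilde\chi$ causes an error of at most
$$C\,\E\int_0^T\la\nu_t,|\chi_N-\tilde\chi|\ra dt+C\,\E\int_{Q_T}|\chi-\tilde\chi|u_N\,dt\,dx.$$
By \eqref{e5.3} and tightness, the upper limit of this error can be made arbitrarily small. The case $s=p$ follows by interpolation.

\medskip\noindent{\bf Step 3. Stability.} Subtracting \eqref{e5.1} from \eqref{e5.2}, we get
$$u_N-u=f_N+\cT\big(\beta(u_N)-u_N-\beta(u)+u\big)-\cS\big(D(\ov B(u_N)-\ov B(u))\big),$$
where
\begin{multline*}
f_N=Je^{t\Delta}(\vf_h*\nu_0)-e^{t\Delta}\mu+\xi_N\\
+\cT\big([\nu^A]-\beta(u_N)\big)-\cS\big([D_\ep\nu^B]-D\ov B(u_N)\big).
\end{multline*}
The map $m\mapsto e^{t\Delta}m$ is bounded and continuous from the probability measures, with the weak topology, into $L^p(Q_T)$. Together with Lemma \ref{l5.2}, \eqref{e5.8} and \eqref{e5.9}, this gives $\E\|f_N\|^p_{L^p}\to0$. By Lemma \ref{l5.1}, $\E\|u_N-u\|^p_{L^p}\to0$.

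In particular, $u\ge0$ and $\int u(t,x)dx\le1$ for a.e. $t$. So, by \eqref{e5.1}, $u$ is a distributional solution. By tightness, we also have $\E\|u_N-u\|_{L^1}\to0$. Now \eqref{e5.6} follows from \eqref{e5.8} and \eqref{e5.9}.\hfill$\Box$

\section{The McKean--Vlasov equation}\label{s6}

Theorem \ref{t5.3} concerns averages over many particles. To obtain \eqref{e1.2}, we need the same averaging along individual paths. This is a second application of Lemma \ref{l3.1}. We fix a nonnegative Borel version of $u$.

\begin{lemma}\label{l6.1}
Let $G$ be a local function, let $g(\rho)=\ov G(\rho)/\rho$, and let $\chi$ be bounded and Borel. Then, as $N\to\infty$,
\begin{equation}\label{e6.1}
\frac1N\sum_i\E\Big|\int_0^T\chi(t,X^i_t)\big(G_i(X_t/\ep)-g(u(t,X^i_t))\big)dt\Big|^2\to0.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} It suffices to argue along a subsequence given by Theorem \ref{t5.3}. Denote the integrand by $z_i(t)$. By the Markov property,
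$$\E\Big(\int_t^Tz_i(s)ds\,\Big|\,{\mathcal F}_t\Big)=\Psi_i(t,X_t)=:\Psi_i(t),$$
with bounded Borel functions $\Psi_i$ such that $\Psi_i(t,\tau_{ij}y)=\Psi_j(t,y)$. We set $z_i=\Psi_i=0$ after time $T$. The left hand side of \eqref{e6.1} equals $2I_N$, where $I_N=\frac1N\sum_i\E\int_0^Tz_i(s)\Psi_i(s)ds$. Up to an error $O(h^2)$, $I_N$ equals
\begin{equation}\label{e6.2}
\E\int_0^{T-h^2}\!\!\int_{\R^d}\frac1{h^2}\int_t^{t+h^2}\frac1N\sum_i\vf_h(x-X^i_s)z_i(s)\Psi_i(s)\,ds\,dx\,dt.
\end{equation}
We shall replace $\Psi_i(s)$ here by a quantity independent of $i$ and $s$.

The process $\Psi_i(t)+\int_0^tz_i(s)ds$ is a uniformly bounded martingale. By the orthogonality of its increments,
\begin{equation}\label{e6.3}
\int_0^T\E|\Psi_i(t+\tau)-\Psi_i(t)|^2dt\le C\tau,\qquad\tau\le1.
\end{equation}
So replacing $\Psi_i(s)$ by $\Psi_i(t)$ in \eqref{e6.2} costs at most $Ch$. Let
$$\theta_i(t)=\E\big(|\Psi_i(t+\ep^2)-\Psi_i(t)|^2\,\big|\,{\mathcal F}_t\big)^{1/2}.$$
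By \eqref{e6.3}, $\int_0^T\E\theta_i(t)dt\le C\ep$.

Call $i$ {\it close} to $(t,x)$ if $|X^i_t-x|\le\ell h$. Among the close particles, let $j$ be the first with minimal $\theta_j(t)$, and put $\Psi^*(t,x)=\Psi_j(t)$. If there is no close particle, put $\Psi^*(t,x)=0$.

By (ii), (iii) and Schur's test, the drift in \eqref{e1.3} has Lipschitz constant at most $C/\ep\le\ep^{-2}$ for large $N$. If $i$ is close, then $|X^i_t-X^j_t|\le2\ell^2\ep$. Lemma \ref{l3.1}, with $U=(\Psi_i-\Psi_j)(t+\ep^2,\cdot)$, therefore gives
$$|\Psi_i(t)-\Psi^*(t,x)|\le C_{2\ell^2}^{1/2}(\theta_i(t)+\theta_j(t))\le2C_{2\ell^2}^{1/2}\theta_i(t).$$
If $i$ is not close and $\vf_h(x-X^i_s)\ne0$, then $|X^i_s-X^i_t|\ge(\ell-1)h$. This event has probability at most $C\ell^{-2}$.

Replacing $\Psi_i(t)$ by $\Psi^*(t,x)$ in \eqref{e6.2}, and using that $\Psi^*$ is bounded, we thus obtain
$$|I_N|\le C\,\E\big\|[\chi\nu^G]-[\chi g(u)\nu]\big\|_{L^1}+C\big(h+\ell^{-2}+C_{2\ell^2}^{1/2}\ep\big).$$
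By \eqref{e5.6}, both $[\chi\nu^G]$ and $[\chi g(u)\nu]$ converge to $\chi\ov G(u)$. The last term tends to zero by \eqref{e5.5}.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{t2.3}.} Existence and uniqueness for \eqref{e1.1} were proved in Section \ref{s5}. Consider the linear operator
$$L^u_t=\frac{\beta(u(t,x))}{u(t,x)}\,\Delta+b(u(t,x))D(x)\cdot\nabla.$$
Its drift is bounded, and its measurable diffusion coefficient differs from $1$ by at most $\delta_0$. If $\delta_0$ is below a constant depending only on $d$, the martingale problem for such an operator is well posed (see \cite{SV}, Section 7.1, and Section 6.4 for the drift). Let $\Pi$ be its solution with initial law $\mu$.

The measures $\E\Pi^N$ are tight on $C([0,T];\R^d)$, because the coefficients of \eqref{e1.3} are bounded. Hence the laws of $\Pi^N$ are tight. Let $\Pi^\infty$ be a limit in law. Its initial marginal is $\mu$. Let $f\in C^\infty_0(\R^d)$ and $s<t$. Let $\Theta$ be a bounded continuous function of the path $w$ up to time $s$, and set
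$$\Xi(w)=\Theta(w)\Big(f(w_t)-f(w_s)-\int_s^tL^u_\tau f(w_\tau)d\tau\Big).$$
By It\^o's formula, $\la\Pi^N,\Xi\ra$ is the sum of the following terms:
\begin{itemize}
\item an average of orthogonal stochastic integrals, whose variance is $O(1/N)$;
\item a term containing $D_\ep-D$, which tends to zero by \eqref{e5.3};
\item two terms which tend to zero by Lemma \ref{l6.1}, with $(G,\chi)=(A,{\bf1}_{[s,t]}\Delta f)$ and $(G,\chi)=(B,{\bf1}_{[s,t]}D\cdot\nabla f)$.
\end{itemize}
Therefore $\E|\la\Pi^N,\Xi\ra|\to0$.

The second estimate in \eqref{e5.3} passes to the time marginals of $\E\Pi^\infty$. Approximating $L^uf$ in $L^{d+1}(Q_T)$ by bounded continuous functions, we conclude that $\la\Pi^\infty,\Xi\ra=0$ a.s. A countable family of such $\Xi$ characterizes the martingale problem. So $\Pi^\infty=\Pi$ a.s., which proves \eqref{e2.6}.

Comparing \eqref{e2.6} with \eqref{e5.6} for $G=\chi=1$, we see that the marginal of $\Pi$ at a.e. time $t$ is $u(t,x)dx$. Hence $\Pi$ is the law of a weak solution to \eqref{e1.2}. Conversely, the marginal densities of any weak solution form a distributional solution to \eqref{e1.1}, and so they equal $u$. Its law therefore solves the martingale problem for $L^u$, and equals $\Pi$.

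The last assertion of the theorem follows from \eqref{e2.6} by Proposition I.2.2 in \cite{Szn}.\hfill$\Box$

\end{document}
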